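\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dmax}{d_{\max}}

\title{Unsplittable Flows of Nearly Optimal Cost\\ with Additive Capacity Violation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goemans conjectured that every single-source flow can be made unsplittable at no extra cost while the load of each arc grows by at most the maximum demand~$\dmax$. The conjecture was refuted in 2026, and it is open whether a violation of~$O(\dmax)$ suffices. Our main result is that it does suffice, in all digraphs, if the cost may grow by an arbitrarily small fraction: for every~$\varepsilon>0$, we compute in polynomial time an unsplittable flow with additive violation~$O(\log(1/\varepsilon))\,\dmax$ and at most~$1+\varepsilon$ times the fractional cost. On the way, we show that violation~$(1+\lambda)\dmax$, arbitrarily close to the optimal bound without costs, can be achieved with cost ratio~$O(1/\lambda)$. To our knowledge, no earlier result for general digraphs combines a violation of~$O(\dmax)$ with any bounded cost ratio.
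\end{abstract}

\section{Introduction}

In many routing problems a request cannot be divided: a shipment travels on one route, and a job runs on one machine. The \emph{single-source unsplittable flow problem}, introduced by Kleinberg~\cite{Kle}, is a basic model of this restriction. We are given a digraph~$G=(V,E)$, a source~$s$, and commodities $i\in[k]\coloneqq\{1,\dots,k\}$ with sinks~$t_i$ and demands~$d_i>0$. A \emph{fractional} flow~$x\in\R_{\geq0}^E$ delivers the demands from~$s$ along any number of paths. An \emph{unsplittable} flow~$y$ uses a single $s$--$t_i$~path~$P_i$ for each commodity, so that $y_e=\sum_{i:e\in P_i}d_i$. Fractional flows are easy to optimize, and the central question is how well they can be approximated by unsplittable ones.

\paragraph*{Capacities and costs.}
Let~$\dmax\coloneqq\max_i d_i$. Dinitz, Garg, and Goemans~\cite{DGG} prove that for every fractional flow~$x$ there is an unsplittable flow~$y$ with
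\begin{equation}\label{eq:DGG}
y_e\leq x_e+\dmax\qquad\text{for all }e\in E.
\end{equation}
One commodity spread over many parallel arcs shows that the coefficient of~$\dmax$ cannot be lowered. Their theorem says nothing about costs. Goemans conjectured that, for any arc costs~$c\geq0$, one can also achieve $c^\top y\leq c^\top x$. In an acyclic digraph, this amounts to writing~$x$ as a convex combination of unsplittable flows that satisfy~\eqref{eq:DGG}; see~\cite{MSS}. Morell and Skutella~\cite{MS} conjectured that in acyclic digraphs the lower bounds $y_e\geq x_e-\dmax$ can be met together with~\eqref{eq:DGG}, and even together with the cost bound.

Cost guarantees with an additive violation have been obtained under structural assumptions. Goemans' conjecture holds for the two-layer networks that arise in machine scheduling~\cite{ST}, and when the demands divide one another~\cite{Sku}. Majthoub Almoghrabi, Skutella, and Warode~\cite{MSW} prove the strongest of the above conjectures for series-parallel digraphs, even with several sources. Traub, Vargas Koch, and Zenklusen~\cite{TVZ} prove it for planar acyclic digraphs with~$2\dmax$ in place of~$\dmax$.

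For general digraphs and demands, the published cost guarantees come with a \emph{multiplicative} violation. Improving on Kolliopoulos and Stein~\cite{KS}, Skutella~\cite{Sku} preserves the cost with $y_e\leq 2x_e+\dmax$. Arguments of this kind round the demands to a geometric scale. The rounding errors add up over all commodities on an arc, which produces an excess proportional to~$x_e$.

\paragraph*{Recent counterexamples.}
In July 2026, Rybin~\cite{Ryb} announced a counterexample to Goemans' conjecture, which has since been formally verified~\cite{AFP}. B\'erczi, Liu, Reis, and Tarnawski~\cite{BLRT} then refuted the conjecture of Morell and Skutella, already in its version without costs. These examples leave open whether a violation of~$O(\dmax)$ is compatible with a cost guarantee. For the cost-preserving version, this question is highlighted by Swamy, Traub, Vargas Koch, and Zenklusen~\cite{STVZ}, who reduce it to rounding with two-sided additive error. Assuming the conjecture of Morell and Skutella, they also obtain deviation~$(1+\lambda)\dmax$ with cost ratio~$1/\lambda$ for every~$\lambda\in(0,1]$.

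\paragraph*{Contribution and outline.}
We give cost guarantees with purely additive violation that need no assumption on the topology or the demands. Section~\ref{sec:prelim} fixes notation and provides the rounding tools. In Section~\ref{sec:thin} we show that a bounded cost ratio is possible for every violation beyond~\eqref{eq:DGG}. Inequalities between vectors are meant arc by arc.

\begin{theorem}\label{thm:small}
Let~$x$ be a fractional flow in an acyclic digraph and let $0<\lambda\leq3$. There is a convex combination $\bar y\leq(1+12/\lambda)\,x$ of unsplittable flows~$y$ that satisfy
\begin{equation}\label{eq:small}
y_e\leq x_e+(1+\lambda)\dmax\qquad\text{for all }e\in E.
\end{equation}
Given costs~$c\geq0$, an unsplittable flow with~\eqref{eq:small} and $c^\top y\leq(1+12/\lambda)\,c^\top x$ can be computed in polynomial time.
\end{theorem}

Up to a constant factor in the cost ratio, this makes the capacity part of the tradeoff in~\cite{STVZ} unconditional.

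In Section~\ref{sec:partial} we route a constant fraction of the flow unsplittably, with additive error~$O(\dmax)$ and without any bias. Section~\ref{sec:main} combines this with Theorem~\ref{thm:small} and yields our main result.

\begin{theorem}\label{thm:main}
Let~$x$ be a fractional flow in an acyclic digraph, let $0<\varepsilon\leq1$, and put $T\coloneqq\lceil\log_{6/5}(4/\varepsilon)\rceil$. There is a convex combination~$\bar y$ with
\[
(1-\varepsilon)\,x\leq\bar y\leq(1+\varepsilon)\,x
\]
of unsplittable flows~$y$ that satisfy, for all~$e\in E$,
\begin{equation}\label{eq:main}
(1-\varepsilon)x_e-(10T+75)\dmax\;\leq\;y_e\;\leq\;x_e+(10T+4)\dmax.
\end{equation}
Given costs~$c\geq0$, an unsplittable flow with~\eqref{eq:main} and $c^\top y\leq(1+\varepsilon)\,c^\top x$ can be computed in time polynomial in the input size and~$\log(1/\varepsilon)$.
\end{theorem}

The coefficient of~$\dmax$ depends neither on the digraph, nor on the number of commodities, nor on the size of~$x_e$. As this coefficient grows, the excess cost decays exponentially. Acyclicity is not needed for the upper bounds, and we obtain the following consequence for minimum-cost routing.

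\begin{corollary}\label{cor:cap}
Consider an arbitrary digraph with capacities~$u$ and costs~$c\geq0$ that admits a fractional flow~$x\leq u$, and let~$\mathrm{OPT}$ be the minimum cost of such a flow. The following unsplittable flows~$y$ can be computed in polynomial time.
\begin{enumerate}[(a)]
\item For $0<\varepsilon\leq1$, one of cost at most $(1+\varepsilon)\mathrm{OPT}$ with $y_e\leq u_e+O(\log(2/\varepsilon))\,\dmax$ for all~$e$.
\item For $0<\lambda\leq3$, if $\dmax\leq\min_eu_e$, one of cost at most $(1+12/\lambda)\mathrm{OPT}$ with $y\leq(2+\lambda)u$.
\end{enumerate}
\end{corollary}

In the setting of~(b), congestion~$3$ at optimal cost is due to Skutella~\cite{Sku}. We know of no earlier cost guarantee for congestion below~$3$.

\begin{remark}
We do not settle the case~$\varepsilon=0$. It remains open whether the cost can be preserved exactly with violation~$O(\dmax)$, and whether the lower bound in~\eqref{eq:main} can be made purely additive as well.
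\end{remark}

The proofs rely on two known results: the integrality of flow polytopes and the theorem of Dinitz, Garg, and Goemans. Treating geometric classes of demands separately is standard; see~\cite{KS,Sku}. Discarding small fractional values before rounding is the idea behind the filtering method of Lin and Vitter~\cite{LV}. Rounding a constant fraction of the variables at a time is familiar from the partial coloring method~\cite{Beck}, which~\cite{BLRT} applies to prefix constraints. The new steps carry out these two operations on unsplittable flows with only additive error. Both use the joint rounding of two flows in Lemma~\ref{lem:joint}.

\section{Preliminaries and notation}\label{sec:prelim}

\paragraph{Flows.}
Unless stated otherwise, $G$ is acyclic. Parallel arcs are allowed. By appending one arc of cost zero per commodity, we may assume that the sinks are distinct nodes other than~$s$ and have no outgoing arcs. We write~$\chi(P)$ for the incidence vector of a path~$P$. The \emph{excess} of an arc vector at a node is its inflow minus its outflow.

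For~$b\in\R^k_{\geq0}$, a \emph{$b$-flow} is a nonnegative arc vector with excess~$b_i$ at each~$t_i$ and excess zero at all remaining nodes other than~$s$. A \emph{flow for~$J\subseteq[k]$} is a $b$-flow with $b_i=d_i$ for~$i\in J$ and $b_i=0$ otherwise. It is a \emph{unit flow for~$J$} if instead $b_i=1$ for~$i\in J$.

Because~$G$ is acyclic, a nonnegative arc vector whose excess is negative only at~$s$ decomposes into flows on paths starting at~$s$. In particular, a flow~$x$ for~$J$ can be written as
\begin{equation}\label{eq:dec}
x=\sum_{i\in J}x^i,\qquad\text{where $x^i$ is an $s$--$t_i$~flow of value~$d_i$.}
\end{equation}
Likewise, an integer unit flow for~$J$ is the sum of one $s$--$t_i$~path for each~$i\in J$. Whenever we decompose a flow, we use some fixed polynomial-time procedure.

We need the theorem of Dinitz, Garg, and Goemans in the following form. The last condition is obtained by first deleting the arcs without flow.

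\begin{lemma}[\cite{DGG}]\label{lem:DGG}
Let~$x$ be a flow for~$J$ and let~$d_i\leq D$ for all~$i\in J$. One can compute in polynomial time an unsplittable flow~$y$ for~$J$ such that $y_e\leq x_e+D$ for all~$e$, and $y_e=0$ whenever~$x_e=0$.
\end{lemma}

\paragraph{Random roundings.}
We describe convex combinations as expectations of random vectors with finitely many outcomes. For~$\gamma>0$, a \emph{$\gamma$-rounding} of a vector~$g\geq0$ is a random vector~$\tilde g$ with
\[
\Ex[\tilde g]=g\qquad\text{and}\qquad
\tilde g_e\in\bigl\{\gamma\lfloor g_e/\gamma\rfloor,\ \gamma\lceil g_e/\gamma\rceil\bigr\}\quad\text{for all }e.
\]
Thus $|\tilde g_e-g_e|<\gamma$, and $\tilde g_e=g_e$ if~$g_e$ is a multiple of~$\gamma$.

The next lemma restates the integrality of flow polytopes, together with the algorithmic version of Carath\'eodory's Theorem; see~\cite[Chapters~14 and~19]{Sch}.

\begin{lemma}\label{lem:round}
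Let~$g\geq0$ be a vector on the~$m$ arcs of an arbitrary digraph, all of whose excesses are multiples of~$\gamma$. Then~$g$ has a $\gamma$-rounding with the same excesses. It has at most~$m+1$ outcomes, which can be listed in polynomial time.
\end{lemma}

We also have to round flows whose demands are not multiples of~$\gamma$. This changes the demands. The following lemma lets us make the same change in two flows at once, so that it cancels in their difference.

\begin{lemma}\label{lem:joint}
Let~$G$ and~$G'$ be acyclic digraphs with the same source and sinks, let~$p$ be a $b$-flow in~$G$, and let~$q$ be a $b$-flow in~$G'$. For every~$\gamma>0$, there are jointly distributed $\gamma$-roundings $\tilde p,\tilde q,\tilde b$ of $p,q,b$ such that~$\tilde p$ and~$\tilde q$ are both $\tilde b$-flows. The outcomes can be listed in polynomial time.
\end{lemma}

\begin{proof}
Take a copy of~$G$ carrying~$p$ and a disjoint copy of~$G'$, with all arcs reversed, carrying~$q$. For each~$i$, add an arc with value~$b_i$ from~$t_i$ in the first copy to~$t_i$ in the second. Add an arc with value~$\sum_ib_i$ from~$s$ in the second copy to~$s$ in the first. All excesses are now zero, so Lemma~\ref{lem:round} applies. Let $\tilde p$, $\tilde q$, and~$\tilde b$ be the rounded values on the first copy, the second copy, and the arcs between the sinks. Flow conservation shows that~$\tilde p$ and~$\tilde q$ are $\tilde b$-flows.
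\end{proof}

\section{Flows without thin arcs}\label{sec:thin}

If an arc carries at least~$\tau$ units of flow, then adding~$\dmax$ multiplies its load by at most $1+\dmax/\tau$. Lemma~\ref{lem:DGG} therefore loses control of the cost only on \emph{thin} arcs, whose flow is positive but very small. Such arcs cannot simply be deleted.

\begin{example}
Let an arc~$e_0$ lead from~$s$ to a node~$v$. Each of~$k$ sinks has unit demand and receives~$1-\delta$ units over an arc from~$v$ and~$\delta$ units over an arc from~$s$. The latter arcs have cost~$1$, and all others are free. Routing every commodity over its expensive arc satisfies~\eqref{eq:DGG} but multiplies the cost by~$1/\delta$. Deleting all expensive arcs raises the load of~$e_0$ by~$k\delta$, which may be arbitrarily large. A good solution must keep about~$k\delta$ of the expensive arcs and discard the rest.
\end{example}

We show that a suitable selection exists in every acyclic digraph.

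\begin{lemma}\label{lem:thick}
Let~$\tau>0$, and let~$x$ be a flow for~$J$ with $d_i\geq2\tau$ for all~$i\in J$. There is a random flow~$x'$ for~$J$ with $\Ex[x']=x$ such that every outcome satisfies, for all~$e\in E$,
\[
|x'_e-x_e|\leq4\tau\qquad\text{and}\qquad x'_e\in\{0\}\cup[\tau,\infty).
\]
The outcomes can be listed in polynomial time.
\end{lemma}

\begin{proof}
Using~\eqref{eq:dec}, put $f\coloneqq\sum_{i\in J}(2\tau/d_i)\,x^i$ and $p\coloneqq x-f$. Then~$p$ is a $b$-flow, where $b_i\coloneqq d_i-2\tau$ for~$i\in J$ and $b_i\coloneqq0$ otherwise. Let~$\tilde f$ be a $2\tau$-rounding of~$f$ from Lemma~\ref{lem:round}. Since~$\tilde f/(2\tau)$ is an integer unit flow for~$J$, there are $s$--$t_i$~paths~$P_i$ with $\tilde f=2\tau\sum_{i\in J}\chi(P_i)$. These paths give a second $b$-flow
\[
q\coloneqq\sum_{i\in J}b_i\,\chi(P_i).
\]
Given~$\tilde f$, let~$\tilde p$ and~$\tilde q$ be the $\tau$-roundings of~$p$ and~$q$ from Lemma~\ref{lem:joint}, and define
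\[
x'\coloneqq\tilde f+\tilde p+(q-\tilde q)=x+(\tilde f-f)+(\tilde p-p)+(q-\tilde q).
\]
The excesses of~$\tilde p-p$ and~$q-\tilde q$ cancel, so~$x'$ has the same excesses as~$x$. The three differences on the right have mean zero, and their entries are bounded in absolute value by~$2\tau$, $\tau$, and~$\tau$. Hence $\Ex[x']=x$ and $|x'_e-x_e|\leq4\tau$.

Now consider an arc~$e$. If~$\tilde f_e>0$, then $\tilde f_e\geq2\tau$, and so $x'_e\geq2\tau-\tau=\tau$. If~$\tilde f_e=0$, then no path~$P_i$ uses~$e$, and so $q_e=\tilde q_e=0$. In this case $x'_e=\tilde p_e$ is a nonnegative multiple of~$\tau$. In particular, $x'\geq0$.

The construction makes two successive random choices, each with polynomially many outcomes that can be listed efficiently.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Put $\tau\coloneqq\lambda\dmax/12$ and $\tau_j\coloneqq2^{-j}\tau$ for~$j\geq0$. Partition the commodities into the classes
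\[
J_0\coloneqq\{i:d_i\geq2\tau\},\qquad J_j\coloneqq\{i:2\tau_j\leq d_i<4\tau_j\}\quad(j\geq1).
\]
The demands in~$J_j$ are at most~$D_j$, where $D_0\coloneqq\dmax$ and $D_j\coloneqq4\tau_j$ for~$j\geq1$. By~\eqref{eq:dec}, we can write $x=\sum_jx^{(j)}$, where~$x^{(j)}$ is a flow for~$J_j$.

For each nonempty class, apply Lemma~\ref{lem:thick} with parameter~$\tau_j$ to~$x^{(j)}$, and call the result~$x'^{(j)}$. Then apply Lemma~\ref{lem:DGG} to~$x'^{(j)}$. This gives an unsplittable flow~$y^{(j)}$ for~$J_j$ with
\[
y^{(j)}_e\leq x'^{(j)}_e+D_j\leq x^{(j)}_e+4\tau_j+D_j.
\]
Summing over the classes, the unsplittable flow $y\coloneqq\sum_jy^{(j)}$ satisfies
\[
y_e\leq x_e+4\tau+\dmax+\sum_{j\geq1}8\tau_j=x_e+\dmax+12\tau=x_e+(1+\lambda)\dmax.
\]

On each arc, either $x'^{(j)}_e=y^{(j)}_e=0$ or $x'^{(j)}_e\geq\tau_j$. Moreover, $D_0/\tau_0=12/\lambda$, and $D_j/\tau_j=4\leq12/\lambda$ for~$j\geq1$. Therefore
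\begin{equation}\label{eq:ratio}
y^{(j)}\leq(1+D_j/\tau_j)\,x'^{(j)}\leq(1+12/\lambda)\,x'^{(j)}.
\end{equation}
Taking expectations and summing gives $\bar y\coloneqq\Ex[y]\leq(1+12/\lambda)\,x$.

Given costs, we list the outcomes of~$x'^{(j)}$ and select a cheapest one. It costs at most~$c^\top x^{(j)}$, and~\eqref{eq:ratio} yields the claimed cost bound.
\end{proof}

\section{Partially unsplittable flows}\label{sec:partial}

Even for~$\lambda=3$, Theorem~\ref{thm:small} may multiply the cost by~$5$. We will apply it only to a small remainder of the flow, after routing all other commodities without any loss in expectation.

\begin{definition}
A \emph{partially unsplittable flow} for~$J$ is a pair~$(y,z)$, together with a subset~$J'\subseteq J$, such that~$y$ is an unsplittable flow for~$J'$ and~$z$ is a flow for~$J\setminus J'$.
\end{definition}

\begin{theorem}\label{thm:partial}
For every flow~$x$ for~$J$, there is a random partially unsplittable flow~$(y,z)$ for~$J$ with the following properties.
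\begin{enumerate}[(i)]
\item $\Ex[y+z]=x$ and $\Ex[z]\leq\frac56x$.
\item Every outcome satisfies, for all~$e\in E$,
\[
|y_e+z_e-x_e|\leq10\,\dmax\qquad\text{and}\qquad z_e\leq\tfrac56x_e+\tfrac{25}2\dmax.
\]
\end{enumerate}
\end{theorem}

The main case is that of demands in~$[1,3/2]$. By Lemma~\ref{lem:round}, one unit of every demand can be placed on a single path. We would like to move the rest of the demand onto that path for many commodities. The difficulty is that a rounded flow does not remember which commodity used which path. When it is decomposed again, a large demand may land on a path that was prepared for a small one.

We avoid this by letting commodities travel in pairs and routing at most one member of each pair. The two units reserved for a pair have room for any single demand. Only the final segments, after the members of a pair have separated, must be fitted to individual demands. The following lemma makes these segments disjoint.

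\begin{lemma}\label{lem:pair}
Let~$F$ be an integer unit flow for~$J$. One can find in polynomial time a family of disjoint pairs in~$J$ and, for each~$i\in J$, a node~$v_i$ and a $v_i$--$t_i$~path~$S_i$ such that:
\begin{enumerate}[(i)]
\item the paths~$S_i$ are pairwise arc-disjoint, and $\sum_{i\in J}\chi(S_i)\leq F$;
\item if~$\{i,j\}$ is a pair, then $v_i=v_j$, and this node is neither~$s$ nor a sink;
\item if~$i$ is in no pair, then $v_i=s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose~$F$ into $s$--$t_i$~paths~$P_i$, and put a token~$i$ on each sink~$t_i$ with~$i\in J$. Visit the nodes~$v\neq s$ in reverse topological order. Form as many pairs as possible among the tokens on~$v$, and leave these tokens there. If a token~$i$ is left over, move it to the predecessor of~$v$ on~$P_i$.

Let~$v_i$ be the final position of token~$i$, and let~$S_i$ be the part of~$P_i$ from~$v_i$ to~$t_i$. No token arrives at a node after that node has been visited, so every unpaired token ends at~$s$. A sink never holds two tokens, so no pair is formed there. Finally, at most one token leaves each node~$v$. Hence at most one path~$S_i$ contains an arc entering~$v$.
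\end{proof}

\begin{lemma}\label{lem:narrow}
Let~$x$ be a flow for~$J$, where $1\leq d_i\leq3/2$ for all~$i\in J$. There is a random partially unsplittable flow~$(y,z)$ for~$J$ with $\Ex[y+z]=x$ and $\Ex[z]\leq\frac56x$ such that every outcome satisfies, for all~$e\in E$,
\[
|y_e+z_e-x_e|\leq5\qquad\text{and}\qquad z_e\leq\tfrac56x_e+\tfrac{25}4.
\]
The outcomes can be listed in polynomial time.
\end{lemma}

\begin{proof}
We construct~$(y,z)$ in four steps. Each random choice is made conditionally on the earlier ones.

\paragraph{Step 1: one unit per commodity.}
Using~\eqref{eq:dec}, put $f\coloneqq\sum_{i\in J}x^i/d_i$. This is a unit flow for~$J$ with $f\geq\frac23x$. Let~$\tilde f$ be a $1$-rounding of~$f$ from Lemma~\ref{lem:round}.

\paragraph{Step 2: one path per pair.}
Apply Lemma~\ref{lem:pair} to~$\tilde f$, and put
\[
\sigma\coloneqq\sum_{i\in J}\chi(S_i)\in\{0,1\}^E,\qquad g\coloneqq\tilde f-\sigma\geq0.
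\]
The integer vector~$g$ sends two units from~$s$ to the node~$v_i=v_j$ for every pair~$\{i,j\}$, and nothing else. All its excesses are even, so Lemma~\ref{lem:round} provides a $2$-rounding~$\tilde g$. As~$g$ is integral, $|\tilde g_e-g_e|\leq1$. Decompose the integer vector $h\coloneqq\tilde g/2$ into paths, with one $s$--$v_i$~path for each pair~$\{i,j\}$. By Lemma~\ref{lem:pair}(ii), $h$ vanishes on all arcs entering a sink.

\paragraph{Step 3: completing the demands of candidates.}
Call one member of each pair its first member, and toss one fair coin. The set~$C$ of \emph{candidates} consists of all unpaired commodities together with either all first members or all second members, depending on the coin.

Let~$G'$ arise from~$G$ by adding a new arc $a_i=(v_i,t_i)$ for every~$i\in C$. This digraph is still acyclic. The arc~$a_i$ stands for the segment~$S_i$. Accordingly, we map a vector~$r$ on the arcs of~$G'$ to the vector
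\[
\pi(r)\coloneqq r|_E+\sum_{i\in C}r_{a_i}\,\chi(S_i)
\]
on~$E$. The map~$\pi$ is linear, monotone, and preserves excesses.

For a paired candidate~$i$, let~$R_i$ be the path of its pair from Step~2, followed by~$a_i$. For an unpaired candidate, let~$R_i$ consist of~$a_i$ alone. Then $w\coloneqq\sum_{i\in C}\chi(R_i)$ is an integer unit flow for~$C$ in~$G'$, with $w|_E=h$ and $w_{a_i}=1$.

Put $b_i\coloneqq d_i-1\in[0,\frac12]$ for~$i\in C$, and $b_i\coloneqq0$ otherwise. We have two $b$-flows, in~$G$ and~$G'$ respectively:
\[
p\coloneqq\sum_{i\in C}\frac{b_i}{d_i}\,x^i,\qquad q\coloneqq\sum_{i\in C}b_i\,\chi(R_i)\leq\frac w2.
\]
The flow~$p$ is where the missing parts of the candidates' demands are currently routed, and~$q$ is where we would like to have them. Let $\tilde p,\tilde q,\tilde b$ be the $1$-roundings from Lemma~\ref{lem:joint}. Then $\tilde b_i\in\{0,1\}$, and
\begin{equation}\label{eq:qw}
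\tilde q\leq\lceil w/2\rceil\leq w.
\end{equation}
Since~$a_i$ is the only arc entering~$t_i$ on which~$w$ is positive, $\tilde q_{a_i}=\tilde b_i$ for~$i\in C$.

\paragraph{Step 4: routing.}
Let $J'\coloneqq\{i\in C:\tilde b_i=0\}$. By~\eqref{eq:qw}, $w-\tilde q$ is an integer unit flow for~$J'$ in~$G'$. Decompose it into paths, and let~$\hat y$ send~$d_i$ units along the path ending at~$t_i$, for each~$i\in J'$. The last arc of this path is~$a_i$, and
\begin{equation}\label{eq:yhat}
w-\tilde q\leq\hat y\leq\tfrac32(w-\tilde q).
\end{equation}
Replacing~$a_i$ by~$S_i$ gives an $s$--$t_i$~walk in~$G$, which is a path because~$G$ is acyclic. So $y\coloneqq\pi(\hat y)$ is an unsplittable flow for~$J'$. We define~$z$ by
\begin{equation}\label{eq:z}
y+z=x+(\tilde f-f)+(\tilde g-g)+(\tilde p-p)+\pi(q-\tilde q).
\end{equation}

\paragraph{The vector~$z$ is a flow for~$J\setminus J'$.}
The vectors~$\tilde f-f$ and~$\tilde g-g$ have zero excess everywhere, and the excesses of the last two terms in~\eqref{eq:z} cancel. Thus~$z$ has the correct excesses, and we only need to show~$z\geq0$. Since $\tilde f-g=\sigma$ and $\tilde g=2h$, we can rewrite~\eqref{eq:z} as
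\[
z=(x-f-p)+\tilde p+\sigma+2h+\pi(q-\tilde q-\hat y).
\]
Here $x-f-p=\sum_{i\in J\setminus C}(1-1/d_i)\,x^i\geq0$ and $\tilde p\geq0$. Let~$w'$ be the vector on~$G'$ that equals~$2h$ on~$E$ and~$1$ on every arc~$a_i$. Then $\pi(w')\leq\sigma+2h$, and hence
\[
z\geq\pi(r)\qquad\text{for}\qquad r\coloneqq w'+q-\tilde q-\hat y.
\]
It suffices to check that~$r\geq0$. For~$e\in E$, the upper bound in~\eqref{eq:yhat} gives
\[
r_e\geq2h_e-\tilde q_e-\tfrac32(h_e-\tilde q_e)=\tfrac12(h_e+\tilde q_e)\geq0.
\]
On a new arc we have $r_{a_i}=d_i-\tilde b_i-\hat y_{a_i}$. If~$i\in J'$, then $\tilde b_i=0$ and $\hat y_{a_i}=d_i$, so~$r_{a_i}=0$. If $i\in C\setminus J'$, then $\tilde b_i=1$ and $\hat y_{a_i}=0$, so $r_{a_i}=d_i-1\geq0$.

\paragraph{Expectations.}
Each of the four differences in~\eqref{eq:z} has mean zero given the choices that precede it. Hence $\Ex[y+z]=x$. By the lower bound in~\eqref{eq:yhat} and by $q\leq w/2$,
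\[
\Ex[y]\geq\Ex[\pi(w-\tilde q)]=\Ex[\pi(w-q)]\geq\tfrac12\Ex[\pi(w)].
\]
Given the outcome of Step~2, each commodity is a candidate with probability at least~$\frac12$. Therefore
\[
\Ex[\pi(w)]\geq\Ex\bigl[h+\tfrac12\sigma\bigr]=\tfrac12\Ex[\tilde g+\sigma]=\tfrac12\Ex[\tilde f]=\tfrac12f\geq\tfrac13x.
\]
It follows that $\Ex[y]\geq\frac16x$ and $\Ex[z]\leq\frac56x$.

\paragraph{Bounds for each outcome.}
The entries of the first three differences in~\eqref{eq:z} have absolute value at most~$1$. Those of $\pi(q-\tilde q)$ have absolute value at most~$2$, because each arc lies on at most one segment~$S_i$. This proves $|y_e+z_e-x_e|\leq5$.

Next, $2h_e\geq g_e-1\geq\tilde f_e-2\geq f_e-3$. Together with~\eqref{eq:qw} and~\eqref{eq:yhat}, this gives
\[
y_e\geq h_e-\lceil h_e/2\rceil\geq\frac{h_e-1}2\geq\frac{f_e-5}4\geq\frac{x_e}6-\frac54.
\]
Thus $z_e\leq x_e+5-y_e\leq\frac56x_e+\frac{25}4$.

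Finally, the construction uses three roundings and one coin. Each has polynomially many outcomes that can be listed efficiently, so the same holds for~$(y,z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
For~$j\geq1$, put $\mu_j\coloneqq(2/3)^j\dmax$ and $J_j\coloneqq\{i\in J:\mu_j<d_i\leq\frac32\mu_j\}$. These classes partition~$J$. By~\eqref{eq:dec}, $x$ is a sum of flows for the individual classes. Apply Lemma~\ref{lem:narrow} to each nonempty class~$J_j$, measuring flow in units of~$\mu_j$, and add the results. Property~(i) follows by linearity. Property~(ii) follows from $\sum_{j\geq1}\mu_j=2\dmax$.
\end{proof}

\section{Convex combinations of nearly optimal cost}\label{sec:main}

We now apply Theorem~\ref{thm:partial} repeatedly to the fractional part and finish with Theorem~\ref{thm:small}.

\subsection{Proof of Theorem~\ref{thm:main}: existence}

Put~$z^0\coloneqq x$. For $\ell=1,\dots,T$, let~$(y^\ell,z^\ell)$ be the result of applying Theorem~\ref{thm:partial} to~$z^{\ell-1}$, a flow for the commodities that have not yet been routed. Write $y'\coloneqq y^1+\dots+y^T$ and $\rho\coloneqq(5/6)^T\leq\varepsilon/4$. Induction on~$\ell$ gives
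\begin{equation}\label{eq:mean}
\Ex[y'+z^T]=x\qquad\text{and}\qquad\Ex[z^T]\leq\rho x.
\end{equation}
Since $\frac{25}2\sum_{\ell\geq0}(5/6)^\ell=75$, it also gives, for every outcome and every arc~$e$,
\begin{equation}\label{eq:sure}
|y'_e+z^T_e-x_e|\leq10T\dmax\qquad\text{and}\qquad z^T_e\leq\rho x_e+75\,\dmax.
\end{equation}

Apply Theorem~\ref{thm:small} with~$\lambda=3$ to~$z^T$. We obtain a random unsplittable flow~$y''$ for the remaining commodities with
\begin{equation}\label{eq:last}
0\leq y''_e\leq z^T_e+4\dmax\qquad\text{and}\qquad\Ex[y''\mid z^T]\leq5z^T.
\end{equation}
Then $y\coloneqq y'+y''$ is an unsplittable flow for all commodities. By~\eqref{eq:sure} and~\eqref{eq:last},
\begin{align*}
y_e&\leq y'_e+z^T_e+4\dmax\leq x_e+(10T+4)\dmax,\\
y_e&\geq y'_e\geq x_e-10T\dmax-z^T_e\geq(1-\rho)x_e-(10T+75)\dmax.
\end{align*}
This proves~\eqref{eq:main}. By~\eqref{eq:mean}, the convex combination $\bar y\coloneqq\Ex[y]$ equals $x-\Ex[z^T]+\Ex[y'']$. Hence~\eqref{eq:mean} and~\eqref{eq:last} yield
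\[
(1-\rho)\,x\leq\bar y\leq x+4\,\Ex[z^T]\leq(1+4\rho)\,x,
\]
and $4\rho\leq\varepsilon$ completes the proof of the existence statement.\qed

\subsection{Proof of Theorem~\ref{thm:main}: the algorithm}

The bounds~\eqref{eq:main} hold for every outcome, so we may make all choices according to cost. Let $\alpha_n\coloneqq1+4(5/6)^n$. This is the factor by which we charge fractional flow when~$n$ rounds remain.

Consider round~$\ell$, and put~$n\coloneqq T-\ell$. Let~$\xi$ be the part of~$z^{\ell-1}$ that belongs to one demand class in the proof of Theorem~\ref{thm:partial}. The pair~$(y,z)$ that Lemma~\ref{lem:narrow} produces from~$\xi$ satisfies
\[
\Ex\bigl[c^\top y+\alpha_n\,c^\top z\bigr]
=c^\top\xi+(\alpha_n-1)\,\Ex[c^\top z]
\leq\bigl(1+\tfrac56(\alpha_n-1)\bigr)c^\top\xi
=\alpha_{n+1}\,c^\top\xi.
\]
We list the outcomes and select one that minimizes $c^\top y+\alpha_n\,c^\top z$. Summing over the classes gives
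\[
c^\top y^\ell+\alpha_{T-\ell}\,c^\top z^\ell\leq\alpha_{T-\ell+1}\,c^\top z^{\ell-1}.
\]
In the last step, the algorithm of Theorem~\ref{thm:small} returns~$y''$ with $c^\top y''\leq5\,c^\top z^T=\alpha_0\,c^\top z^T$. Adding these inequalities, we obtain
\[
c^\top(y'+y'')\leq\alpha_T\,c^\top x\leq(1+\varepsilon)\,c^\top x.
\]

There are $T=O(\log(2/\varepsilon))$ rounds, each with at most~$k$ nonempty classes. For rational input, the numbers stay of polynomial size. Indeed, the usual greedy path decomposition only subtracts flow values. Every entry of~$z^\ell$ is then an integer combination of the numbers~$d_i$ and~$\mu_j$, of entries of~$z^{\ell-1}$, and of such entries multiplied by~$\mu_j/d_i$. So each round multiplies a common denominator by at most one fixed integer of polynomial encoding length.\qed

\begin{proof}[Proof of Corollary~\ref{cor:cap}]
Compute a minimum-cost fractional flow~$x\leq u$. As~$c\geq0$, we can cancel all directed cycles without increasing the cost or the flow on any arc. The support of~$x$ is then acyclic. Apply Theorem~\ref{thm:main} to this subgraph for~(a), and Theorem~\ref{thm:small} for~(b).
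\end{proof}

\begin{remark}
In an acyclic digraph, Theorem~\ref{thm:main} also covers costs of arbitrary sign. Delete the nodes that are not reachable from~$s$, and let~$\varphi(v)$ be the cost of a cheapest $s$--$v$~path. The reduced costs $c_{(v,v')}+\varphi(v)-\varphi(v')$ are nonnegative, and they lower the cost of every flow by $c_{\min}\coloneqq\sum_id_i\,\varphi(t_i)$. Applying the theorem to the reduced costs gives an unsplittable flow with~\eqref{eq:main} and
\[
c^\top y\leq c^\top x+\varepsilon\,(c^\top x-c_{\min}).
\]
Thus the loss is only an $\varepsilon$-fraction of what~$x$ pays beyond uncapacitated shortest-path routing.
\end{remark}

\end{document}
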